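# Probabilistic Evaluation of First-Order Queries via Möbius Inversion over Partition Lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the data complexity of probabilistic query evaluation on tuple-independent databases for all first-order sentences, and hence for all Boolean queries of relational algebra. Möbius inversion turns the probability of a query into an infinite linear combination of homomorphism counts. We prove that the query can be evaluated in polynomial time if the patterns with non-zero coefficient have bounded treewidth, and that evaluation is #W[1]-hard otherwise. Negation, equality, self-joins, quantifier alternation and arity are all unrestricted.

The criterion comes from the framework of Curticapean, Dell and Marx and of Roth for counting small patterns. The new work lies on the algorithmic side, where the patterns are as large as the database. We show that for first-order queries bounded treewidth forces a very shallow structure, and that this structure allows us to lower the arity of the database.

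We also show that #W[1]-hardness cannot be replaced by #P-hardness. Unless FP = #P, some first-order query is neither polynomial-time solvable nor #P-hard.

## 1 Introduction

In a tuple-independent probabilistic database, each fact is present with a given probability, independently of the others. For a fixed sentence $Q$, the problem $\mathrm{PQE}(Q)$ asks for the probability that $Q$ holds. Grädel, Gurevich and Hirsch [9] showed that this can be #P-hard even for a conjunctive query. The central result of the area is the dichotomy of Dalvi and Suciu [6]: for every union of conjunctive queries, $\mathrm{PQE}(Q)$ is in FP or #P-hard. Kenig and Suciu [11] extended its hardness part to probabilities in $\{0,\frac12,1\}$.

Unions of conjunctive queries are only the positive part of relational algebra, and the rest has been studied fragment by fragment. Olteanu and Huang [17] treated certain self-join-free queries with disequalities. Fink and Olteanu [7] classified non-repeating queries with negation, and Gribkoff, Van den Broeck and Suciu [10] a family of two-variable formulas with negated atoms. Monet [15] classified part of one family of Boolean combinations of conjunctive queries. In another direction, Amarilli and Ceylan [1] classified the homomorphism-closed queries of arity two. To our knowledge, it has remained open which first-order queries are tractable.

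Parameterized counting has a uniform tool for questions of this kind. Building on Lovász [14], Curticapean, Dell and Marx [4] showed that a finite linear combination of homomorphism counts is as hard as its hardest term. Roth [22] made this into a method. One expands a restricted counting problem by Möbius inversion over the lattice of flats of a graphic matroid, determines which terms survive cancellation, and reads off the complexity from their treewidth. Möbius functions also appear in [6], but on a lattice of subqueries, which depends on the syntax of unions of conjunctive queries.

We apply Roth's method to the possible worlds of a database. For a database $D$ whose facts carry weights $w$, it gives

$$\sum_{W\subseteq D,\ W\models Q}\ \prod_{e\in W}w_e=\sum_K\frac{\widehat Q(K)}{|K|!}\,\hom(K,D),\qquad \widehat Q(K)=\sum_{K'\le K}\mu(K',K)\,[K'\models Q].\tag{1}$$

Here $K$ ranges over finite sequences of facts, called patterns, and $K'$ over the ways of splitting the vertices of $K$. A pattern with a repeated fact never counts as a model. We call $K$ *supported* if $\widehat Q(K)\neq0$.

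### 1.1 Our results

Sentences are evaluated over the elements that occur in the possible world. This is the active-domain semantics, and it covers all of relational algebra.

**Theorem 1 (Intuitive version).** *Let $Q$ be a first-order sentence. If the supported patterns have bounded treewidth, then $\mathrm{PQE}(Q)$ is in FP. Otherwise it is #W[1]-hard.*

Unless FPT = #W[1], this determines exactly which first-order queries are tractable. Our hardness notion is weaker than the #P-hardness that [6] obtains for unions of conjunctive queries. For first-order logic this cannot be avoided.

**Theorem 2.** *If $\mathrm{FP}\neq\#\mathrm P$, there is a first-order sentence $Q$ such that $\mathrm{PQE}(Q)$ is neither in FP nor #P-hard.*

Under a parity condition, the sign argument of [22] excludes all cancellation, and the criterion can be read off from the models.

**Corollary 3.** *Let $Q$ be a first-order sentence such that any two models with equally many facts have the same number of elements modulo 2. If the Gaifman graphs of the models have bounded vertex-cover number, then $\mathrm{PQE}(Q)$ is in FP. Otherwise it is #W[1]-hard.*

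### 1.2 Techniques

Hardness follows the scheme of [4, 22]: products of databases isolate any single term of (1). The algorithm cannot follow that scheme, because exponentially many terms of (1) contribute. It is obtained in three steps.

In Section 4 we consider queries that are multiplicative over disjoint unions. If their supported patterns have bounded treewidth, then these patterns are forests of stars. The proof rewires many copies of a hypothetical other term and shows, by counting, that some rewiring of large treewidth survives.

In Section 5 we pass to arbitrary first-order queries, using locality and a nilpotency argument. Every supported pattern becomes simple once boundedly many vertices are fixed.

In Section 6 we replace the database by a linear combination of databases that split into pieces of smaller arity. The combination has the same homomorphism counts from all supported patterns, so we can use induction on the arity.

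Several ingredients adapt known ideas. Our splittings are the fractures of Peyerimhoff et al. [18]. The signed sums in Section 5 follow Cai, Fürer and Immerman [2]. The exchange identity (7) is modelled on the theory of locally threshold testable languages [23]. Irreducibility of lineage polynomials is also used in [11]. Theorem 2 uses Ladner's method [12], which Chen, Thurley and Weyer [3] applied to pattern counting.

## 2 Preliminaries

### 2.1 Patterns and homomorphisms

Fix a finite relational signature $\sigma$, in which nullary symbols are allowed. A *fact* is an expression $R(a_1,\dots,a_k)$. A *pattern* is a finite sequence $K=(e_1,\dots,e_m)$ of facts, possibly with repetitions, taken up to renaming of its elements. We call these elements *vertices* and write $|K|=m$. The argument positions of the facts are the *slots* of $K$. Thus a pattern is a sequence of symbols together with a partition of the slots.

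We write $K'\le K$, and call $K'$ a *splitting* of $K$, if the symbols agree and the partition of $K'$ refines that of $K$. The splittings of $K$ form a product of partition lattices, which is the lattice of flats of a graphic matroid. Its Möbius function is denoted by $\mu$.

The *Gaifman graph* of $K$ joins two vertices if they occur in a common fact. Treewidth and paths refer to this graph. The *components* of $K$ are the classes of facts connected through shared vertices. A component is a *star* if some vertex occurs in all its facts.

A *host* $D$ is a finite list of facts with weights. A homomorphism $\varphi$ from $K$ to $D$ is a sequence $(d_1,\dots,d_m)$ of entries of $D$ with $K\le(d_1,\dots,d_m)$. It induces a map on vertices. Its weight $w(\varphi)$ is the product of the weights of the $d_i$, and $\hom(K,D)=\sum_\varphi w(\varphi)$.

### 2.2 Queries and first-order logic

The *incidence structure* of a pattern has a point for each vertex and for each entry. Unary predicates record the symbols, and binary relations record the slots. Additional isolated points are allowed and ignored.

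A *query* is a map $f$ from patterns to $\mathbb Q$ that ignores the order of the facts and vanishes on patterns with a repeated fact. It is *first-order* if it is a linear combination of indicator functions of first-order sentences about the incidence structure. Every first-order sentence over $\sigma$ defines such a query. Put

$$Z_f(D)=\sum_{W\subseteq D}f(W)\prod_{e\in W}w_e .$$

Equal facts of $D$ can be merged by adding their weights. With $w_e=p_e/(1-p_e)$, the expected value of $f$ is $Z_f(D)/\prod_e(1+w_e)$. Probabilities equal to 1 are handled by scaling all probabilities and interpolating. So PQE is equivalent to computing $Z_f$ for positive rational weights. Interpolation also yields the part $Z_f^{[m]}(D)$ that is homogeneous of degree $m$.

For a finite set $C$ of constants, the signature $\sigma_C$ has one symbol for each way of filling some positions of a symbol of $\sigma$ with constants. Its arity is the number of unfilled positions. Reading $f$ over $\sigma_C$ gives a query $f^C$. Constants are not vertices of a $\sigma_C$-pattern, so disjoint union $\sqcup$ over $\sigma_C$ means gluing along $C$. Sentences that mention constants are treated in the same way.

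We use three standard facts; see [13].

* **Composition.** For each $q$ there are finitely many types of quantifier rank $q$. If two structures are glued along named points, the type of the result is determined by the types of the parts. Disjoint unions of $q$ and of $q+1$ copies of a structure have the same type.
* **Hanf's theorem.** For each $q$ there is $d$ with the following property. Two structures have the same rank-$q$ type if some bijection between them preserves the isomorphism types of the balls of radius $d$.
* **Gaifman's theorem.** Every sentence is a Boolean combination of statements of this form: there are $s$ points, pairwise at distance more than $2\rho$, whose balls of radius $\rho$ satisfy a given formula.

### 2.3 Parameterized counting

We call a problem *#W[1]-hard* if, with an oracle for it, the $k$-cliques of a graph can be counted in time $g(k)\,n^{O(1)}$ for a computable $g$. If such a problem is in FP, then FPT = #W[1]; see [8].

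**Theorem 4 (Dalmau and Jonsson [5]).** *Let $\mathcal C$ be a recursively enumerable class of structures of bounded arity and unbounded treewidth. Counting the homomorphisms from a structure $A\in\mathcal C$ to an arbitrary structure, parameterized by $|A|$, is #W[1]-hard.*

## 3 The homomorphism expansion of a query

**Definition 5.** For a query $f$ let $\hat f(K)=\sum_{K'\le K}\mu(K',K)f(K')$. A pattern $K$ is *supported* if $\hat f(K)\ne0$. We write $\mathrm{tw}(f)$ for the supremum of the treewidths of the supported patterns.

Möbius inversion gives $f(K)=\sum_{K'\le K}\hat f(K')$. Summing this over all sequences of $m$ entries of $D$ yields

$$Z_f^{[m]}(D)=\frac1{m!}\sum_{|K|=m}\hat f(K)\hom(K,D).\tag{2}$$

Coefficients that ignore the order of the facts are uniquely determined by such an identity. Indeed, let $D$ be $K$ itself with variable weights $w_1,\dots,w_m$. The coefficient of $w_1\cdots w_m$ on the right is $\sum_{K'\le K}\hat f(K')$, and these sums can be inverted.

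**Lemma 6.** *If $f$ is computable and $\mathrm{tw}(f)=\infty$, then computing $Z_f$ is #W[1]-hard.*

*Proof.* Let $K$ be supported with $|K|=m$, and let $B$ be a structure, viewed as a host with weights 1. For $K'\le K$ and $I\subseteq[m]$, let $D_{K',I}$ contain the coordinatewise pairing of the $i$-th fact of $K'$, for $i\in I$, with each fact of $B$ that has the same symbol.

A homomorphism to $D_{K',I}$ is a pair of homomorphisms to the two factors. Inclusion–exclusion over $I$ keeps those that use each entry of $K'$ exactly once. By (2),

$$\sum_{I\subseteq[m]}(-1)^{m-|I|}Z^{[m]}_f(D_{K',I})=\sum_{L\le K'}\hat f(L)\hom(L,B).$$

Möbius inversion over $K'\le K$ gives $\hat f(K)\hom(K,B)$, and hence $\hom(K,B)$. The supported patterns can be enumerated, so Theorem 4 applies. ∎

A query is *derived* from $f$ if it is a linear combination of queries $K\mapsto f^C(K\sqcup E)$, for fixed $\sigma_C$-patterns $E$, possibly restricted to some of the symbols. Queries derived from first-order queries are first-order.

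**Lemma 7.** *If $g$ is derived from $f$, then $\mathrm{tw}(g)\le \mathrm{tw}(f)$.*

*Proof.* It suffices to treat $g(K)=f^C(K\sqcup E)$. Read $K\sqcup E$ as a $\sigma$-pattern. A splitting of it consists of a splitting $K'$ of $K$ and an independent splitting $L$ of the remaining slots, which are those of $E$ and those holding constants. Hence $g(K)=\sum_{K'\le K}\sum_L\hat f(K',L)$, and therefore $\hat g(K')=\sum_L\hat f(K',L)$. The Gaifman graph of $K'$ is a subgraph of that of $(K',L)$. ∎

Let $f$ be first-order. Take the formal linear combinations of $\sigma_C$-patterns, with product $\sqcup$. Factor out those $z$ for which $f^C(z\sqcup E)=0$ for all $E$, and call the quotient $\mathcal A_C$. By composition, $\mathcal A_C$ is a finite-dimensional commutative algebra, and all eigenvalues of a pattern in it are 0 or 1. Two consequences will be used.

* Every linear functional on $\mathcal A_C$ is a query derived from $f$.
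* The radical of $\mathcal A_C$ is the common kernel of the algebra homomorphisms $\mathcal A_C\to\mathbb Q$.

## 4 Multiplicative queries

**Lemma 8.** *Let $\chi$ be a first-order query with $\chi(\emptyset)=1$ and $\chi(K\sqcup L)=\chi(K)\chi(L)$ for all $K,L$. If $\mathrm{tw}(\chi)<\infty$, then every component of every supported pattern is a star.*

The proof takes up this section. By composition, $\chi$ has values in $\{0,1\}$. The lattice below $K\sqcup L$ is a product, so $\hat\chi$ is multiplicative too. The exponential formula then gives an identity of formal power series in the weights:

$$\log Z_\chi(D)=\sum_{K\text{ connected}}\frac{\hat\chi(K)}{|K|!}\hom(K,D).\tag{3}$$

A nullary fact $e$ is not supported, since $\chi(e)^2=\chi(e\sqcup e)=0$. Assume for a contradiction that some connected supported pattern is not a star.

### 4.1 Building a wire

Let $\rho$ be the largest radius in a Gaifman normal form of $\chi$. Call a pointed ball of radius $\rho$ *allowed* if it occurs in a pattern on which $\chi$ is 1.

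**Claim 9.** *$\chi(K)=1$ if and only if all balls of $K$ are allowed.*

*Proof.* One direction is the definition. For the other, let $E$ be a disjoint union of many copies of patterns witnessing that the balls of $K$ are allowed. Then $E$ and $K\sqcup E$ satisfy the same statements of the normal form. So $\chi(K)=\chi(K\sqcup E)=\chi(E)=1$. ∎

With variable weights, $Z_\chi(D)$ is multilinear with constant term 1. Its irreducible factors therefore have disjoint sets of variables. Call two entries of $D$ *linked* if their variables occur in the same factor. Linked entries stay linked when $D$ is enlarged, because the new variables can be set to zero.

**Claim 10.** *There is a host $D_0$ with two linked facts $a,b$ that are copies of each other on disjoint non-empty sets of elements.*

*Proof.* Choose a connected supported non-star $K$ that is minimal under $\le$. A connected splitting of $K$ is again a non-star. Take $K$ itself as the host in (3). By minimality, the coefficient of $w_1\cdots w_m$ is $\hat\chi(K)\ne0$. So all facts of $K$ are linked.

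Being equal, or linked in some finite set of facts, is an equivalence relation that is invariant under renaming elements. Let $\mathcal K$ be the class containing the facts of $K$. No element occurs in all members of $\mathcal K$.

Let $a\in\mathcal K$ and let $x$ occur in $a$. Pick $a'\in\mathcal K$ without $x$. Exchanging $x$ with a fresh element fixes $a'$, so it preserves $\mathcal K$. Replacing the elements of $a$ one at a time in this way produces $b$. ∎

Form a chain of more than $4\rho$ copies of $D_0$, identifying the fact $b$ of each copy with the fact $a$ of the next. Delete the last $b$ and call the result $P$. The *tail* of $P$ is the tuple of elements of the first $a$, and its *head* is the tuple of the deleted $b$. Tail and head have distance more than $4\rho$.

For a directed multigraph $G$, the host $\Lambda(G)$ has one such tuple for each node. For each edge $e$ it has a copy of $P$, with its own weight vector $w_e$, joining the tuples of the two ends. If $G$ is a directed path, all copies of $a$ in $\Lambda(G)$ are linked.

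A sublist of $\Lambda(G)$ selects a *state* $s_e\subseteq P$ on each edge. Assign each point of a copy of $P$ to the nearer end, breaking ties towards the tail. Whether the balls around the points assigned to a node are all allowed depends only on the multisets of states of its outgoing and incoming edges.

Let $\mathcal R$ be the real polynomial ring in variables $x_s,y_s$ for $\emptyset\ne s\subseteq P$, and put $x_\emptyset=y_\emptyset=1$. By Claim 9 there is a linear functional $\lambda$ on $\mathcal R$, with $\lambda(1)=1$ and with values 0 or 1 on monomials, such that

$$Z_\chi(\Lambda(G))=\sum_{(s_e)}\ \prod_e w_e^{s_e}\ \prod_{v}\lambda\Big(\prod_{e\text{ out of }v}x_{s_e}\prod_{e\text{ into }v}y_{s_e}\Big).\tag{4}$$

### 4.2 A second Möbius inversion

Define $L_\alpha\in\mathcal R\otimes\mathcal R$, for non-zero exponent vectors $\alpha$, by

$$\sum_s w^s\,x_s\otimes y_s=\exp\Big(\sum_\alpha w^\alpha L_\alpha\Big).$$

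The *cumulants* of $\lambda$ are given by Möbius inversion over the partitions $\pi$ of $[d]$:

$$\kappa_d(u_1,\dots,u_d)=\sum_\pi\mu(\pi,\hat1)\prod_{B\in\pi}\lambda\Big(\prod_{i\in B}u_i\Big).$$

A *diagram* $\Gamma$ is a pattern with one binary symbol for each $\alpha$. In other words, it is a directed multigraph with labelled edges. To define its value $\kappa(\Gamma)$, put $L_\alpha$ on each edge labelled $\alpha$, with the first factor at the tail and the second at the head. Then apply $\kappa_d$ at each node of degree $d$.

Regard $G$ as a host that has, for each edge $e$ and each $\alpha$, a fact of weight $w_e^\alpha$. In (4), expand the exponentials and write $\lambda$ in terms of its cumulants. This gives

$$Z_\chi(\Lambda(G))=\sum_\Gamma\frac{\kappa(\Gamma)}{|\Gamma|!}\hom(\Gamma,G)=\exp\Big(\sum_{\Gamma\text{ connected}}\frac{\kappa(\Gamma)}{|\Gamma|!}\hom(\Gamma,G)\Big).\tag{5}$$

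**Claim 11.** *If $\kappa(\Gamma)\ne0$, then $\Gamma$ has treewidth at most $t'=2\,\mathrm{tw}(\chi)+3$.*

*Proof.* Let $K$ be supported. Sort the homomorphisms from $K$ to $\Lambda(G)$ by the entry of $P$ to which each fact is sent. This choice determines which vertices go to the tuples of nodes. Call the other vertices interior.

Facts connected through interior vertices must go to the same edge of $G$. Make each such class an edge of a diagram $\Gamma$, labelled by the multiset of entries of $P$ that it uses. Identify two ends of edges whenever a non-interior vertex of $K$ forces them onto the same node. The homomorphisms with the given choice then have total weight $\hom(\Gamma,G)$.

To each node of $\Gamma$ assign its non-interior vertices and the classes of its incident edges, including their interior vertices. These sets are connected in the incidence graph of $K$. The sets of adjacent nodes intersect, and each point lies in at most two sets. The incidence graph has treewidth at most $\mathrm{tw}(\chi)+1$, so $\Gamma$ has treewidth at most $t'$.

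Thus (2) gives an expansion of $Z_\chi(\Lambda(G))$ that uses only diagrams of treewidth at most $t'$. It coincides with (5) by the uniqueness shown after (2). That argument applies because, for sufficiently many parallel edges, any finitely many of the sums $\sum_e w_e^\alpha$ are algebraically independent. ∎

**Claim 12.** *If $\Gamma=(V,E)$ is connected and $|E|>|V|$, then $\kappa(\Gamma)=0$.*

*Proof.* Suppose not. For $\pi\in S_N^E$, take $N$ copies of $\Gamma$ and permute the heads of the copies of each edge $e$ by $\pi_e$. Call the result $\Gamma_\pi$. The function $F(\pi)=\kappa(\Gamma_\pi)$ is non-zero, since $F(\mathrm{id})=\kappa(\Gamma)^N$.

Write each $L_\alpha$ occurring in $\Gamma$ as a sum of $d$ product tensors. Then $F$ is a linear combination of the functions $\pi\mapsto[\pi\cdot i=j]$ with $i,j\in[d]^{E\times[N]}$. These span a translation-invariant space of dimension at most $d^{2|E|N}$.

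Choose translates of $F$ one after another, each non-zero at a point where the earlier ones vanish, until their supports cover the group. They are linearly independent. Hence $F$ is non-zero at no fewer than $(N!)^{|E|}/d^{2|E|N}$ points.

By Claim 11, each of these diagrams has treewidth at most $t'$. A proper minor-closed class contains at most $n!\,c^n$ labelled graphs on $n$ vertices, for a constant $c$ [16]. As degrees are bounded, each simple graph on $V\times[N]$ underlies $\Gamma_\pi$ for at most $2^{O(N)}$ choices of $\pi$. So there are at most $(N!)^{|V|}\,2^{O(N)}$ such points, a contradiction for large $N$. ∎

**Claim 13.** *If $\Gamma=(V,E)$ is connected and $|E|=|V|$, then $\kappa(\Gamma)=0$.*

*Proof.* Let $v$ lie on the unique cycle, and contract the tensors at all other nodes. The cycle leaves an element $B\in\mathcal R\otimes\mathcal R$. The trees attached to $v$ leave elements $u_1,\dots,u_l\in\mathcal R$. Thus $\kappa(\Gamma)=\kappa_{l+2}(B,u_1,\dots,u_l)$.

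Let $\|p\|$ be the sum of the absolute values of the coefficients of $p$. This norm is submultiplicative, and $|\lambda(p)|\le\|p\|$. So for small real $z$ and $u=\sum_i z_iu_i$, we can define $\lambda^z(p)=\lambda(pe^u)/\lambda(e^u)$. Its cumulants are analytic in $z$, with Taylor series

$$\kappa^z_d(\cdot)=\sum_{n\ge0}\kappa_{d+n}(\cdot,u,\dots,u)/n!.$$

Consider a connected multigraph with more edges than nodes, carrying $B$ on its edges and $\kappa^z$ at its nodes. Each Taylor coefficient of its value is a linear combination of values of diagrams obtained by subdividing edges and attaching trees. By Claim 12, the value is zero.

Apply $p\mapsto p-\lambda^z(p)$ to both factors of $B$, and let $m\in\mathcal R$ be the image of the result under multiplication. Expand $\lambda^z(m^n)$ in cumulants, as a sum over the partitions of $2n$ factors. Partitions with a singleton contribute nothing, and the centring does not change cumulants of order at least two. If there is no singleton but some block has size at least three, then a component has more edges than nodes, and the term vanishes.

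Only pairings remain. Wick's formula for a quadratic form gives

$$\sum_{n\ge0}\lambda^z(m^n)\frac{x^n}{n!}=\det(I-2xM)^{-1/2}.$$

Here $M$ is the product of the symmetrized matrix of $B$ and the matrix of $\kappa_2^z$, on the finite-dimensional span of the factors of $B$.

The left side is entire, since $|\lambda^z(m^n)|=O(\|m\|^n)$. So the determinant has no zero and is constant. Hence $\kappa_2^z(B)=\operatorname{tr}M=0$ for all small $z$. Differentiating in $z_1,\dots,z_l$ at zero gives $\kappa(\Gamma)=0$. ∎

*Proof of Lemma 8.* By Claims 12 and 13, only trees occur in the exponent of (5). Let $G$ be a directed cycle with weight vectors $w_1,\dots,w_j$, and let $G_n$ be its cyclic $n$-fold cover. For a tree $\Gamma$ we have $\hom(\Gamma,G_n)=n\hom(\Gamma,G)$. Therefore $Z_\chi(\Lambda(G_n))=Z_\chi(\Lambda(G))^n$.

Define the matrix $T(w)$ by $T(w)_{s,s'}=w^s\lambda(y_sx_{s'})$. By (4), every product $A=T(w_1)\cdots T(w_j)$ satisfies $\operatorname{tr}A^n=(\operatorname{tr}A)^n$ for all $n\ge1$. So $A$ has at most one non-zero eigenvalue, counted with multiplicity, and $\bigwedge^2A$ is nilpotent.

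By Levitzki's theorem [20], a semigroup of nilpotent matrices is simultaneously strictly triangularizable. Thus there is $j$ such that all products of $j$ matrices $T(w)$ have rank at most one.

Now let $G$ be a directed path with weight vectors $w_0,\dots,w_{j+1}$. By (4),

$$Z_\chi(\Lambda(G))=p(w_0)^{\mathsf T}\,T(w_1)\cdots T(w_j)\,q(w_{j+1})$$

for vectors of polynomials $p$ and $q$. Over the field of rational functions in $w_1,\dots,w_j$, this is a polynomial in $w_0$ times a polynomial in $w_{j+1}$. By Gauss's lemma, no irreducible factor contains variables of both $w_0$ and $w_{j+1}$. This contradicts the fact that all copies of $a$ are linked. ∎

## 5 The shape of supported patterns

Let $r\ge1$ be the maximum arity, and let $C$ be a set of vertices of a pattern $K$. A fact is *low* if fewer than $r$ of its slots lie outside $C$. The *$C$-components* are the classes of facts connected through vertices outside $C$. We call $C$ a *core* if each $C$-component either consists of low facts or has a vertex outside $C$ that occurs in all its facts.

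**Lemma 14.** *Let $f$ be first-order with $\mathrm{tw}(f)=t<\infty$. There are $b$ and $h$ such that every supported pattern has a core of size at most $b$ and no path on more than $h$ vertices.*

*Proof.* Suppose not. A *link* is a pair of slots at the same vertex. We first find supported patterns with arbitrarily many *marked* facts and with at most $2r$ links at each vertex.

If there are arbitrarily long paths, choose a fact for each edge of such a path and mark it. At each inner vertex of the path, link the two consecutive facts.

Otherwise there are patterns without a small core. If $C$ is not a core, some $C$-component has no common vertex and contains a fact $e$ with $r$ slots outside $C$. For each vertex $x$ of $e$, this component contains facts $e'$ and $e''$ that share a vertex $y\notin C$, where $x$ occurs in $e'$ but not in $e''$. Link $e$ to $e'$ at $x$, and $e'$ to $e''$ at $y$.

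This gives a *knot*: at most $2r+1$ facts that are connected by links and have no common vertex. Mark $e$, add the at most $2r$ vertices $x$ and $y$ to $C$, and repeat. Starting from $C=\emptyset$, we obtain arbitrarily many knots whose links lie at disjoint sets of vertices.

A splitting *keeps* a link if its two slots stay at one vertex. Replace $K$ by a minimal supported splitting that keeps all links. It still contains the path or the knots, and it has treewidth at most $t$.

**Cutting into blocks.** Take a binary tree decomposition of width at most $t$, with the facts assigned to distinct leaves. Descend from the root, always into the child with more marked facts. This yields arbitrarily many nested sets of facts, with a marked fact between any two. Each set shares at most $t+1$ vertices with its complement.

By the sunflower lemma, we may assume that these boundaries pairwise intersect in one set $X$. The facts are now partitioned into a sequence of *blocks*. A vertex outside $X$ occurs in one block or in two consecutive blocks.

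By merging consecutive blocks we can arrange blocks $B_0,\dots,B_{m+1}$, with $m$ arbitrarily large, such that each of $B_1,\dots,B_m$ has the following property.

> (∗) The block contains a set of facts that has no common vertex outside $X$ and is connected by links at vertices occurring in this block only.

Indeed, at most $t+1$ knots have a link in $X$, and every other knot lies within boundedly many consecutive blocks. In the other case, $X$ cuts the path into at most $t+2$ subpaths, one of which crosses arbitrarily many blocks. A piece of it that runs from one block to the next but one has no common vertex outside $X$.

**A signed sum.** Give the links at each vertex distinct indices in $[2r]$. A *colouring* $\beta$ assigns a vector in $\{\pm1\}^{2r}$ to each slot. Let $K^\beta$ be obtained by splitting each vertex according to the colours. Let $\varepsilon(\beta)$ be the product of $\beta(s)_i\beta(s')_i$ over all links $\{s,s'\}$, where $i$ is the index of the link.

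We have $K'\le K^\beta$ exactly if $K'\le K$ and $\beta$ is constant on the vertices of $K'$. The sum of $\varepsilon(\beta)$ over these $\beta$ vanishes unless $K'$ keeps all links. Hence

$$\sum_\beta\varepsilon(\beta)f(K^\beta)=\sum_{K'\le K\text{ keeping all links}}2^{2r|V(K')|}\hat f(K').\tag{6}$$

By minimality only $K'=K$ contributes, so the sum is non-zero.

Fix the colours at all boundary vertices and in $B_0$ and $B_{m+1}$, in such a way that the sum over the remaining colours is still non-zero. Put $k=(t+1)2^{2r}$. Regard the coloured copies of the vertices of $X$ as members of a fixed set $C$ of $k$ constants.

A *context* is a $\sigma_C$-pattern with $k$ left ports and $k$ right ports, which are distinct and may be isolated. Contexts are multiplied by gluing right ports to left ports. Use the coloured copies of the other boundary vertices as ports. Each block $B_i$ becomes a signed sum $A_i$ of contexts, and

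$$f^C(A_0A_1\cdots A_mA_{m+1})\ne0.$$

**Nilpotency.** Let $\mathcal S$ be the finite semigroup of types of contexts, for a quantifier rank that determines $f^C$. Let $\mathcal I\subseteq\mathbb Q[\mathcal S]$ be the ideal generated by all signed sums $A$ that arise as above from a block with property (∗), for any $K$. Let $\mathcal N$ be the ideal of all $x$ with $f^C(uxv)=0$ for all contexts $u,v$. We have shown that no power of $\mathcal I$ lies in $\mathcal N$. We now prove the opposite.

Write $\mathrm{cl}(w)$ for the pattern obtained by gluing the right ports of a context $w$ to its own left ports. Let $e$ be a context of idempotent type, and let $n$ be large. Cut $e^n\cdot e^nwe^n\cdot e^n$ at the two dots and reconnect the ends crosswise. This preserves all balls of the radius in Hanf's theorem, so

$$e\,w\,e\ \equiv\ e\sqcup\mathrm{cl}(e^nwe^n).\tag{7}$$

Thus, for a generator $A$ and possibly empty contexts $u,v$, we have $e\,uAv\,e\equiv e\sqcup z$ with $z=\mathrm{cl}(e^nuAve^n)$.

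Let $\chi:\mathcal A_C\to\mathbb Q$ be an algebra homomorphism. It is derived from $f$, so Lemmas 7 and 8 apply to it. The element $z$ is a signed sum over the colourings of the vertices private to one block. As in (6), $\chi(z)$ is a linear combination of values $\hat\chi(K')$, where $K'$ keeps the links at these vertices. By (∗), each such $K'$ has a component that is not a star. So $\chi(z)=0$, and $z$ lies in the radical of $\mathcal A_C$.

The radical is nilpotent, and $(e\sqcup z)(e\sqcup z')\equiv e\sqcup z\sqcup z'$. Hence $e\mathcal Ie$ is nilpotent modulo $\mathcal N$, and so is the ideal $\mathcal Ie\mathcal I$. Every product of $|\mathcal S|$ elements of $\mathcal S$ has the form $uev$ with $e$ idempotent [19]. Therefore $\mathcal I^{|\mathcal S|+2}\subseteq\sum_e\mathcal Ie\mathcal I$. A finite sum of nilpotent ideals is nilpotent, which gives the contradiction. ∎

## 6 The algorithm

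The next lemma concerns homomorphism counts only.

**Lemma 15.** *Fix $r\ge1$, $b$ and $h$. Given a host $D$ with $N$ entries, one can compute in polynomial time rationals $a_i$ and hosts $D_i$ such that*

$$\hom(K,D)=\sum_i a_i\hom(K,D_i)$$

*for every pattern $K$ with $|K|\le N$, a core of size at most $b$, and no path on more than $h$ vertices.*

*Moreover, each $D_i$ comes with a set $X$ of boundedly many elements and a partition into parts that pairwise share only elements of $X$. Each part has a set $Y$ of at most $r$ elements such that all its facts have fewer than $r$ slots outside $X\cup Y$.*

### 6.1 Unfolding a host

We extend $\hom(K,\cdot)$ linearly to formal combinations of hosts. Let $V$ be the set of elements of $D$, and let $X\subseteq V$. Let $D^0$ consist of the entries with fewer than $r$ slots outside $X$. For $\emptyset\ne Y\subseteq V\setminus X$, let $D_Y$ consist of the entries that contain all elements of $Y$.

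For an integer $j\ge0$, glue the following parts along $X$, keeping them otherwise disjoint:

* one copy of $D^0$;
* for $|Y|$ odd, one copy of $D_Y$ and $j$ copies of $D_Y\cap D^0$;
* for $|Y|$ even, $j$ copies of $D_Y$ and one copy of $D_Y\cap D^0$.

For bounded $X$, this host has the form required in Lemma 15. The number of homomorphisms from $K$ to it is a polynomial in $j$ of degree at most $N$. Let $U_XD$ be the combination of the hosts for $j=0,\dots,N$ that extrapolates to $j=-1$.

For a homomorphism $\varphi:K\to D$, the *$X$-components* are the classes of facts connected through vertices that are not mapped into $X$. Call $X$ *valid* for $\varphi$ if the image of each $X$-component lies in $D^0$ or has a common element outside $X$. A lift of $\varphi$ to the glued host chooses a part for each $X$-component. By inclusion–exclusion,

$$\hom(K,U_XD)=\sum_\varphi w(\varphi)\,[X\text{ is valid for }\varphi].$$

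For a function $F$ on the subsets of $V$, put

$$\mathsf S_BF=\sum_{|X|\le B}\ \sum_{X'\subseteq X}(-1)^{|X\setminus X'|}F(X').$$

If $F(X)$ depends only on $X\cap J$, where $|J|\le B$, then the inner sum vanishes unless $X\subseteq J$. In that case $\mathsf S_BF=F(V)$. Define $T_BD=\mathsf S_B(X\mapsto U_XD)$, which is computable in polynomial time for fixed $B$.

The operator $T_B$ does not preserve homomorphism counts exactly. We show that its error involves only simpler patterns.

### 6.2 The error of an unfolding

A *cored pattern* is a pattern with a numbered core $C$ and a rooted forest of height at most $h$ on the remaining vertices. The non-core vertices of each fact must lie on one branch of the forest. Depth-first search turns each pattern of Lemma 15 into a cored pattern.

The *label* of a non-core vertex $v$ is the set of facts whose lowest non-core vertex is $v$. In a label, core vertices are named by their numbers and other vertices by their depths. The *type* of $v$ consists of its label and the set of types of its children. Its *rank* is the ordinal

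$$\mathrm{rk}(v)=\bigoplus_\tau\omega^{\mathrm{rk}(\tau)},$$

where $\tau$ runs through the distinct types of the children and $\oplus$ is the natural sum. A vertex has larger rank than its children. The rank of a cored pattern is the rank of a virtual parent of the roots. For bounded core size, only finitely many types and ranks occur.

**Claim 16.** *Let $K$ be a cored pattern with $|C|\le c$ and $|K|\le N$. Then $\hom(K,D)-\hom(K,T_cD)$ is a linear combination, with coefficients independent of $D$, of counts $\hom(K',D)$. Each $K'$ is a cored pattern of smaller rank, with $|K'|=|K|$ and a core of size at most $(r+2)c$.*

*Proof.* Call an $X$-component *exposed* if it contains a core vertex that is not mapped into $X$. Since $C$ is a core, all other $X$-components satisfy the validity condition automatically.

For $Z\subseteq V$, let $\nu(X,Z)$ be 1 if the image of every exposed component lies in $D^0$ or has a common element in $Z\setminus X$, and 0 otherwise. There are at most $c$ exposed components, each with at most $r$ common elements. Hence $[X\text{ is valid}]=\mathsf S_{rc}(Z\mapsto\nu(X,Z))$.

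Fix $X$ and $Z$. The value $\nu(X,Z)$ depends only on which vertices $\varphi$ sends to which elements of $X\cup Z$. Record this by a partial map $S_C$ on the core and a partial map $S$ on the other vertices. For fixed $S_C$, write the value as $\nu(S)$. By Möbius inversion on the Boolean lattice,

$$\nu(S)=\sum_{S'\subseteq S}\gamma(S'),\qquad\text{where}\quad \gamma(S)=\sum_{S'\subseteq S}(-1)^{|S\setminus S'|}\nu(S').$$

The term $\gamma(\emptyset)$ depends on $X$ and $Z$ only through their intersections with $\varphi(C)$. It equals 1 when $\varphi(C)\subseteq X$. After applying $\mathsf S_{rc}$ and $\mathsf S_c$, these terms therefore contribute exactly $\hom(K,D)$.

A term with $S\ne\emptyset$ counts homomorphisms that extend $S$ and restrict to $S_C$ in the prescribed way. Sum it over $X$ and $Z$, treating their at most $c+rc$ elements as new core vertices. Remove all distinctness conditions on core vertices by Möbius inversion. The result is a combination of counts $\hom(K',D)$. Here $K'$ arises from $K$ by merging the vertices of $\operatorname{dom}S$ into old or new core vertices, and possibly identifying core vertices.

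The coefficients are polynomials in $|V|$. Adding isolated elements to $V$ changes none of the homomorphism counts, including $\hom(K,T_cD)$. So we may substitute $|V|=0$ in the coefficients.

Delete $\operatorname{dom}S$ from the forest, and attach each remaining vertex to its nearest remaining ancestor. The enlarged core is a core, because a star whose common vertex enters the core consists of low facts. It remains to show that the rank drops when $S\ne\emptyset$ and $\gamma(S)\ne0$.

Call a vertex *touched* if its subtree meets $\operatorname{dom}S$. We show that siblings of equal type are either both touched or both untouched.

For $S'\subseteq S$, we have $\nu(S')=0$ exactly if there is a set of facts with these properties:

* it is connected through vertices that are not sent into $X$, and it contains such a core vertex;
* it contains a fact with $r$ slots that are not sent into $X$;
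* for each $z\in Z\setminus X$, it contains a fact with no vertex sent to $z$.

Suppose that $u$ is touched and that a sibling $u_0$ of the same type is not. There is a label-preserving and parent-preserving map from the subtree of $u$ to that of $u_0$. Extended by the identity, it sends facts to facts. It preserves the three properties, and its image avoids the subtree of $u$. So $\nu(S')$ does not depend on the part of $S'$ in that subtree, and $\gamma(S)=0$. This is a contradiction.

Now compare ranks. In an untouched subtree the labels are only renamed, so its rank does not grow. Untouched siblings of equal type still have equal types.

We claim, by induction from the leaves, that a touched vertex $v$ is replaced by vertices of rank less than $\mathrm{rk}(v)$. If $v$ is deleted, its replacements come from its children, and the claim follows. Otherwise some type $\tau$ of children of $v$ is touched, and then all children of that type are touched. The summand $\omega^{\mathrm{rk}(\tau)}$ is replaced by finitely many summands with smaller exponents. No other type increases its contribution, so the rank of $v$ drops. Applying this to the virtual parent proves the claim. ∎

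*Proof of Lemma 15.* Put $c_1=b$ and $c_{i+1}=(r+2)c_i$. Apply Claim 16 repeatedly, with these core bounds. At each stage the remaining patterns have finitely many ranks, and the largest of them strictly decreases. Ordinals are well-founded, so no pattern remains after some number $\ell$ of stages, which depends only on the signature, $b$ and $h$. Thus

$$\hom\big(K,\ (1-T_{c_1})(1-T_{c_2})\cdots(1-T_{c_\ell})D\big)=0$$

for all $K$ under consideration. Expanding the product expresses $\hom(K,D)$ through non-empty compositions of the operators $T_{c_i}$. Every resulting host was produced by some $U_X$, so it has the required form. Since $\ell$ is constant, the computation takes polynomial time. ∎

### 6.3 The dichotomy

**Theorem 17 (Theorem 1, restated).** *Let $f$ be a first-order query. If $\mathrm{tw}(f)<\infty$, then $Z_f$ can be computed in polynomial time. Otherwise, computing $Z_f$ is #W[1]-hard.*

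*Proof.* Hardness is Lemma 6. For the algorithm we use induction on the maximum arity $r$. If $r=0$, there are only finitely many distinct facts.

Let $r\ge1$, and let $D$ have $N$ entries. By Lemma 14, Lemma 15 applies to all supported patterns with at most $N$ facts. So (2) gives

$$Z_f(D)=\sum_{m\le N}\sum_i a_i\,Z_f^{[m]}(D_i).$$

By interpolation, it suffices to compute $Z_f$ on a host of the form described in Lemma 15.

Treat $X$ as a set of constants. The parts are then disjoint $\sigma_X$-hosts. For each part $H$ put

$$z_H=\sum_{W\subseteq H}\Big(\prod_{e\in W}w_e\Big)W\ \in\ \mathcal A_X.$$

The desired value is $f^X\big(\prod_Hz_H\big)$. The algebra $\mathcal A_X$ is one of finitely many fixed algebras, so we only need the coordinates of each $z_H$.

Each coordinate equals $Z_g(H)$ for a fixed query $g$ derived from $f$. Once the elements of $Y$ are made constants too, $H$ uses only symbols of arity less than $r$. The restriction of $g^Y$ to these symbols is first-order, and its supported patterns have bounded treewidth by Lemma 7. Only finitely many such queries arise, and the induction hypothesis applies to each of them. ∎

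## 7 Consequences and limits

*Proof of Corollary 3.* By Rota's theorem [21], $\mu(K',K)$ is non-zero with sign $(-1)^{|V(K')|-|V(K)|}$. All splittings of $K$ have equally many facts. As in the treatment of congruent linear combinations in [22], the parity condition gives all non-zero summands of $\widehat Q(K)$ the same sign. So the supported patterns are exactly those obtained from models by identifying vertices.

Identifying vertices does not increase the vertex-cover number, which bounds the treewidth. Conversely, an unbounded vertex-cover number gives arbitrarily large matchings. The endpoints of a matching with $\binom k2$ edges can be identified to form a $k$-clique. Now apply Theorem 17. ∎

*Proof of Theorem 2.* Let $M$ be a deterministic multitape machine that accepts or rejects $1^n$ after $n$ steps. From $M$ we can compute a sentence $Q_M$ whose models consist of:

* a linear order on $n\ge2$ elements;
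* the standard encoding, on pairs of elements, of an accepting run of $M$ on $1^n$;
* a binary relation $E$ that is the graph of a permutation.

If $M$ accepts only finitely many inputs, the models have bounded size, and $\mathrm{PQE}(Q_M)$ is in FP. If $M$ accepts all but finitely many inputs, then $\mathrm{PQE}(Q_M)$ is #P-hard. Indeed, give probability 1 to the order and the run. Give probability $\frac12$ to the $E$-facts at the ones of a given $n\times n$ matrix with entries 0 and 1. The resulting probability is the permanent divided by a known power of two, and computing the permanent is #P-hard [24].

By the recursion theorem, we can choose $M$ so that it runs the following process for $n$ steps. For $i=1,2,\dots$ the process performs two brute-force searches.

1. It searches for an input on which the $i$-th polynomial-time machine fails to compute $\mathrm{PQE}(Q_M)$.
2. It then searches for an input on which the $i$-th polynomial-time oracle machine, with oracle $\mathrm{PQE}(Q_M)$, fails to compute the permanent.

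The machine accepts if the process is in a search of the first kind when it is stopped.

If a search of the first kind never ends, then $M$ accepts almost all inputs, and a #P-hard problem lies in FP. If a search of the second kind never ends, then $M$ accepts finitely many inputs, and the permanent reduces to a problem in FP. Both cases contradict $\mathrm{FP}\ne\#\mathrm P$. So all searches end, which proves the theorem. ∎

## 8 Conclusion and further work

Treewidth in the Möbius expansion governs probabilistic evaluation for all first-order queries, although the expansion is infinite and its patterns are as large as the input. The criterion is semantic, and we give no procedure for testing it.

Lemma 6 holds for every computable query, whereas the algorithm uses the locality of first-order logic in Claim 9 and in (7). Locality fails in monadic second-order logic. That logic defines, for example, the rooted forests, whose weighted number is a determinant. It would be interesting to know whether bounded treewidth still implies a polynomial-time algorithm there. Another question is how the classification changes when quantifiers range over a fixed domain given with the input.
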